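\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\bf The matching, cut and traveling salesman polytopes\\
have no small hyperbolic lifts}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that if the perfect matching polytope on $n$ vertices is a projection of an
affine section of the cone of a hyperbolic polynomial $p$, then
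$\deg p\geq\exp(cn^{1/4})$. Nothing is assumed about the number of variables or the
coefficients of $p$. The same bound holds for the cut polytope, for the traveling salesman
polytope and for close approximations of the matching polytope. Thus the superpolynomial
lower bounds for linear and semidefinite formulations extend to all of hyperbolic
programming.
\end{abstract}

\section{Introduction, Hyperbolic lifts}

Let $p$ be a real form of degree $d$ on $\R^m$ with $p(e)=1$. It is \emph{$e$-hyperbolic}
if, for every $x\in\R^m$, the roots $\lambda_1(x)\geq\dots\geq\lambda_d(x)$ of
$t\mapsto p(x-te)$ are real. Put
$$
N_e=\{x:\lambda_d(x)\geq0\},\qquad C_e=\{x:\lambda_d(x)>0\},
$$
and write $x\preceq y$ when $y-x\in N_e$. G{\aa}rding \cite{gar} proved that $N_e$ is a
closed convex cone with interior $C_e$, and that $p/p(u)$ is $u$-hyperbolic, with the same
cones, for every $u\in C_e$. The roots in the direction $u$ will be denoted by
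$\lambda^{(u)}_j(x)$.

\begin{definition}
A set $Q$ has a \emph{hyperbolic lift of degree $d$} if $Q=\pi(N_e\cap L)$, where
$N_e\subset\R^m$ is the cone of a hyperbolic polynomial of degree $d$, $L$ is an affine
subspace and $\pi$ is an affine map. The dimension $m$ is arbitrary.
\end{definition}

A lift turns linear optimization over $Q$ into a hyperbolic program. The degree is the
parameter of the barrier $-\ln p$, which governs the iteration bound of interior point
methods \cite{gul,ren}. Several hyperbolic constraints are combined by multiplying their
polynomials.

\begin{example}
The polynomial $x_1\cdots x_d$ gives linear extended formulations with $d$ inequalities.
The determinant of a symmetric $d\times d$ matrix gives semidefinite extended formulations
of size $d$. See \cite{gpt,survey} for lifts over general cones.
\end{example}

In \cite{gur} Gurvits asked which facts about positive semidefinite matrices survive for
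hyperbolic polynomials, and showed that all spectral statements about \emph{two} matrices
do. He also recalled the problem of whether $N_e$ always has a semidefinite
representation. That problem now has a negative answer: some cones $N_e$ are not
spectrahedral \cite{oa1}, and some have no semidefinite lift at all \cite{oa2}. It was
known earlier that spectrahedral representations can need exponential size \cite{rrsw}.
So hyperbolic programs are more expressive than semidefinite ones, and one may hope that
they give short descriptions of the basic polytopes of combinatorial optimization. We show
that they do not.

Let $PM_n$, for even $n$, be the convex hull of the indicator vectors of the perfect
matchings of $K_n$. For a set $U$ of vertices, let $y(\delta(U))$ be the sum of the
coordinates of $y$ over the edges with exactly one end in $U$. By Edmonds' theorem
\cite{edm}, $PM_n$ is given by
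$$
y\geq0,\qquad y(\delta(v))=1\ \mbox{ for all vertices }v,\qquad
y(\delta(U))\geq1\ \mbox{ for all $U$ of odd size.}
$$
Let $COR_n$ be the convex hull of the matrices $xx^{T}$, $x\in\{0,1\}^n$. It is affinely
isomorphic to the cut polytope of $K_{n+1}$ \cite{des}. Here is the closest earlier work.

\begin{description}
\item[Linear lifts.] Following Yannakakis \cite{yan}, Fiorini, Massar, Pokutta, Tiwary and
de Wolf \cite{fio} proved the lower bound $2^{\Omega(n)}$ for $COR_n$. Rothvoss \cite{rot}
proved it for $PM_n$, and Braun and Pokutta \cite{bp} extended his result to
approximations.
\item[Semidefinite lifts.] Lee, Raghavendra and Steurer \cite{lrs} proved the bound
$2^{\Omega(n^{2/13})}$ for $COR_n$. Their argument turns a lift into a sum of squares by
taking square roots of matrices, an operation which a general cone $N_e$ does not have.
Symmetric lifts of $PM_n$ were treated in \cite{sym}. We also recall a 2026 announcement
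by OpenAI of an exponential bound for all semidefinite lifts of $PM_n$. We have not
consulted it, and we claim no priority in the semidefinite case.
\item[Hyperbolic lifts.] The general lower bounds known to us come from lengths of chains
of faces \cite{gpt,sau,survey}. For the degree of a lift of a polytope they give no more
than about its dimension.
\end{description}

In the next three statements $c>0$ is an absolute constant and $n$ is sufficiently large.

\begin{theorem}\label{main}
Let $n$ be even, and let $Q\supset PM_n$ have a hyperbolic lift of degree at most
$\exp(cn^{1/4})$. Then there are a point $y\in Q$ and a set $U$ of odd size such that
$$
y(\delta(v))=1\ \mbox{ for all vertices }v,\qquad y(\delta(U))\leq1-n^{-1/4}.
$$
In particular, every hyperbolic lift of $PM_n$ has degree greater than $\exp(cn^{1/4})$.
\end{theorem}

\begin{theorem}\label{cut}
Every hyperbolic lift of $COR_n$, and hence of the cut polytope of $K_{n+1}$, has degree
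greater than $\exp(cn^{1/4})$.
\end{theorem}

\begin{corollary}
\begin{enumerate}
\item Every hyperbolic lift of the traveling salesman polytope on $n$ cities has degree
$\exp(\Omega(n^{1/4}))$.
\item Let $n$ be even and let $P_n$ be the convex hull of all matchings of $K_n$. If
$P_n\subset Q\subset(1+n^{-5/4})P_n$, then every hyperbolic lift of $Q$ has degree greater
than $\exp(cn^{1/4})$.
\end{enumerate}
\end{corollary}

\begin{proof}
Faces and affine images of a polytope inherit its lifts. Yannakakis \cite{yan} showed that
$PM_n$ is a projection of a face of a traveling salesman polytope on $O(n)$ cities. This
gives the first part. For the second, take $y$ and $U$ from Theorem \ref{main}. The weight
of $y$ on the edges inside $U$ is
$$
\frac{|U|-y(\delta(U))}{2}\ \geq\ \frac{|U|-1+n^{-1/4}}{2}\ >\ (1+n^{-5/4})\frac{|U|-1}{2},
$$
while a matching has at most $(|U|-1)/2$ edges there.
\end{proof}

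The idea of the proof is as follows. Gurvits' theorem on two vectors implies that a
\emph{section} of a cone $N_e$ can resemble the $r$-dimensional cross-polytope only if $d$
is exponential in $r$ ({\bf Section 2}). This alone says nothing about lifts, since the
cross-polytope has a linear lift of size $2r$. The difference is that affine relations
between points of $Q$ need not hold between their preimages. We restore these relations by
averaging. Averages of the preimages over suitable random families of vertices are almost
polynomial in the parameters of the family, and a polynomial is almost affine on a small
scale. {\bf Section 3} turns this into a general criterion. {\bf Sections 4} and {\bf 5}
verify the criterion for the two polytopes.

Making averages almost polynomial is an idea from communication complexity, due to Razborov
\cite{raz} and Sherstov \cite{she}. Studying a lift on a small scale, where it is smooth,
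is in the spirit of Scheiderer \cite{sch}.

\section{Spectral inequalities}

The following is Proposition 1.2 of \cite{gur}. It rests on the solution of the Lax
conjecture \cite{hv,lpr}.

\begin{proposition}\label{transfer}
For $u\in C_e$ and $x,y\in\R^m$ there are real symmetric $d\times d$ matrices $A,B$ such
that, for all real $\alpha,\beta$, the numbers $\lambda_j^{(u)}(\alpha y+\beta x)$ are the
eigenvalues of $\alpha A+\beta B$.
\end{proposition}

Two vectors at a time are enough for the Golden--Thompson argument of Ahlswede and Winter
\cite{aw}. Hyperbolic bounds like the next one are known \cite{sz}; we include the short
proof.

\begin{lemma}\label{signs}
Let $u\in C_e$ and $-u\preceq x_i\preceq u$ for $1\leq i\leq r$. If $d\leq\exp(r/32)$,
then there are signs $s_i=\pm1$ with
$$
\sum_{1\leq i\leq r}s_ix_i\preceq\frac r4\,u .
$$
\end{lemma}

\begin{proof}
Put $\Phi(y)=\sum_j\exp\lambda_j^{(u)}(y)$. Apply Proposition \ref{transfer} to any $y$
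and to $x=x_i/4$, so that $\|B\|\leq1/4$. By the Golden--Thompson inequality
$\tr\exp(A+B)\leq\tr(\exp A\exp B)$,
$$
\frac{\Phi(y+x)+\Phi(y-x)}2\leq\tr(\exp A\,\cosh B)\leq\cosh(1/4)\,\Phi(y)
\leq\exp(1/32)\,\Phi(y).
$$
Starting from $\Phi(0)=d$ and choosing the signs one at a time, we get
$\Phi(\frac14\sum s_ix_i)\leq\exp(r/16)$. Hence $\lambda_1^{(u)}(\sum s_ix_i)\leq r/4$.
\end{proof}

For $u\in C_e$ put
$$
\tr_u(x)=\sum_j\lambda_j^{(u)}(x),\qquad \|x\|_u^2=\sum_j\lambda_j^{(u)}(x)^2 .
$$
Since $p(u+tx)=p(u)\prod_j(1+t\lambda_j^{(u)}(x))$, these are the first derivative and
minus the second derivative of $\ln p(u+tx)$ at $t=0$. So $\tr_u$ is linear, and
$\|x\|_u^2$ is a nonnegative quadratic form, that is, a sum of squares of linear forms.
Clearly
\begin{equation}\label{order}
x\preceq\|x\|_u\,u .
\end{equation}
The next normalization is the argument of Kiefer and Wolfowitz \cite{kw}. Compare the
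rescaling of semidefinite factorizations in \cite{bdp}.

\begin{lemma}\label{scale}
The convex hull of a nonempty finite set $Z\subset C_e$ contains a vector $u_0$ such that
$\|z\|_{u_0}\leq d$ for all $z\in Z$.
\end{lemma}

\begin{proof}
Let $u_0$ maximize $\ln p$ on the convex hull. Then $\tr_{u_0}(z-u_0)\leq0$, so
$\tr_{u_0}(z)\leq d$. The roots of $z$ are positive, so
$\|z\|_{u_0}\leq\tr_{u_0}(z)$.
\end{proof}

\section{Parity models, A criterion for large degree}

Fix a large integer $r$ and put $R=600r^3$. In this section $t$ runs over the odd integers
between $0$ and $R$.

\begin{lemma}\label{markov}
There are real numbers $c_t$ with $\sum_t t|c_t|\leq\frac1{18r}$ such that
\begin{equation}\label{quad}
g(1)-\sum_tc_t\,g(t)=g(0)+g'(0)
\end{equation}
for every univariate polynomial $g$ of degree at most $r$.
\end{lemma}

\begin{proof}
The quantity $\max_t|g(t)|/t$ is a norm on these polynomials. By the Hahn--Banach theorem
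it is enough to show that $|g(1)-g(0)-g'(0)|\leq\frac1{18r}$ when this norm is at most
$1$.

Write $g(\xi)=g(0)+\xi h(\xi)$, and put $b=|g(0)|$ and $H=\max_{[0,R]}|h|$. Then
$|h(t)|\leq1+b$ for all $t$. Markov's inequality gives $|h'|\leq2r^2H/R\leq H/12$ on
$[0,R]$. Every point of $[0,R]$ is within distance $1$ of some $t$, so
$H\leq1+b+H/12$, and $H\leq2(1+b)$. Thus on $[0,R]$
$$
|h'|\leq\frac{4r^2(1+b)}R\leq\frac{1+b}6 .
$$
The identity $2g(0)=3g(1)-g(3)+3(h(3)-h(1))$ now gives $2b\leq6+(1+b)$, so $b\leq7$.
Finally,
$$
|g(1)-g(0)-g'(0)|=|h(1)-h(0)|\leq\frac{32r^2}{R}\leq\frac1{18r}.
$$
\end{proof}

We work with vectors of counts $\nu=(\nu_0;\nu_1^+,\nu_1^-,\dots,\nu_r^+,\nu_r^-)$, and
denote the corresponding unit vectors by $\eps_0,\eps_i^{\pm}$. For $s\in\{\pm1\}^r$ put
$$
\ell_s(\nu)=\nu_0+\sum_{1\leq i\leq r}\nu_i^{s_i}-1 .
$$
For each $i$ define five vectors $v_{ij}$, with weights $w_j$, by the table
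$$
\begin{array}{c|ccccc}
j&1&2&3&4&5\\ \hline
v_{ij}&\eps_0+2\eps_i^+&\eps_0+2\eps_i^-&\eps_0&3\eps_0&\eps_i^++\eps_i^-\\
w_j&1&1&1&-1&-2\\
\ell_s(v_{ij})&1+s_i&1-s_i&0&2&0
\end{array}
$$
They satisfy the affine relation
\begin{equation}\label{rel}
\sum_jw_j=0,\qquad\sum_jw_jv_{ij}=0 .
\end{equation}
Let $\T$ be the set of all the vectors $tv_{ij}$. Then $|\T|\leq1500r^4$ and
$0\leq\ell_s(tv_{ij})\leq3t$. Every $\nu\in\T$ has coordinate sum less than $3R$ and obeys
the parity conditions
\begin{equation}\label{par}
\nu_i^++\nu_i^-\ \mbox{ is even for all }i,\qquad \nu_0+\sum_i\nu_i^+\ \mbox{ is odd.}
\end{equation}

For a measure $\mu$ and a function $g$ on a finite set $X$ we write
$\mu(g)=\sum_x\mu(x)g(x)$. Norms and orthogonality of real functions on a finite set refer
to the uniform probability distribution.

\begin{definition}\label{model}
Let $X$ be a finite subset of a real vector space. A \emph{parity model of order $r$} on
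$X$ consists of a subspace $V\subset\R^X$, a random key $\omega$ with finitely many values
and, for each key, probability distributions $\mu_{\omega,\nu}$ on $X$ ($\nu\in\T$) and
affine functions $f_{\omega,s}$ ($s\in\{\pm1\}^r$). We require the following.
\begin{enumerate}
\item[(a)] $0\leq f_{\omega,s}\leq r^9$ on $X$, and
$\mu_{\omega,\nu}(f_{\omega,s})=\ell_s(\nu)$.
\item[(b)] For each $g\in V$ and each $\omega$, the function
$\nu\mapsto\mu_{\omega,\nu}(g)$ agrees on $\T$ with a polynomial of degree at most $r$.
\item[(c)] For each $g\perp V$ and each $\nu\in\T$, we have
$\E_\omega\,\mu_{\omega,\nu}(g)^2\leq\exp(-r/4)\,\|g\|^2$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{crit}
Let $r$ exceed a suitable absolute constant, and let $X$ carry a parity model of order
$r$. Suppose that $Q\supset X$ has a hyperbolic lift of degree $d\leq\exp(r/32)$. Then $Q$
contains a point $y$ of the affine hull of $X$ such that $f_{\omega,s}(y)\leq-1/r$ for
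some $\omega$ and $s$.
\end{theorem}

\begin{proof}
We prove that for \emph{every} map $a:X\to N_e$ there are $\omega$, $s$ and a signed
measure $\theta$ on $X$ with
\begin{equation}\label{goal}
\sum_x\theta(x)=1,\qquad\sum_x|\theta(x)|\leq3,\qquad\theta(a)\in N_e,\qquad
\theta(f_{\omega,s})\leq-1/r .
\end{equation}
This is enough. Indeed, if $Q=\pi(N_e\cap L)$, choose $a(x)\in N_e\cap L$ with
$\pi(a(x))=x$. Then $\theta(a)\in N_e\cap L$, and $y=\pi(\theta(a))=\sum_x\theta(x)x$ is
the required point.

We may assume that $a$ takes values in $C_e$. Otherwise apply the result to $a+\tau e$ and
let $\tau\downarrow0$ along a sequence on which $\omega,s$ are constant and $\theta$
converges.

\medskip\noindent
\emph{Step 1: the averages are almost polynomial.}
By Lemma \ref{scale} there is a probability distribution $\rho$ on $X$ such that
$u_0=\rho(a)$ satisfies $\|a(x)\|_{u_0}\leq d$ for all $x$. Write $a=a'+a''$, where the
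coordinates of $a'$ lie in $V$ and those of $a''$ are orthogonal to $V$. Write
$\|\cdot\|^2_{u_0}$ as a sum of squares of linear forms, and apply (c) to the composition
of each form with $a''$. Orthogonal projection does not increase norms, so
$$
\E_\omega\sum_{\nu\in\T}\|\mu_{\omega,\nu}(a'')\|_{u_0}^2
\leq1500r^4\exp(-r/4)\,d^2\leq1500r^4\exp(-3r/16).
$$
For large $r$ this is at most $\eta^2$, where $\eta=1/(7r^9)$. Fix a key for which the sum
is at most $\eta^2$, and drop $\omega$ from the notation. Put
$\bar a(\nu)=\mu_\nu(a)\in C_e$. By (b) there is a polynomial map
$q:\R^{2r+1}\to\R^m$ of degree at most $r$ with
\begin{equation}\label{close}
\|\bar a(\nu)-q(\nu)\|_{u_0}\leq\eta,\qquad\nu\in\T .
\end{equation}

\medskip\noindent
\emph{Step 2: one vector dominates all $r$ pairs.}
Apply \eqref{quad} to the coordinates of $\xi\mapsto q(\xi v_{ij})$ and use \eqref{rel}.
For every $i$ we get
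$$
\sum_jw_j\Big(q(v_{ij})-\sum_tc_t\,q(tv_{ij})\Big)
=\sum_jw_j\big(q(0)+q'(0)v_{ij}\big)=0 .
$$
By \eqref{close}, the left side with $\bar a$ in place of $q$ has $\|\cdot\|_{u_0}$ at
most $6(1+\sum_t|c_t|)\eta\leq7\eta$. Using \eqref{order} and $\bar a(\nu)\succeq0$, we
obtain
\begin{equation}\label{dom}
\bar a(v_{i1})+\bar a(v_{i2})\ \preceq\ \bar a(3\eps_0)+2\bar a(v_{i5})
+\sum_{j,t}|w_jc_t|\,\bar a(tv_{ij})+7\eta\,u_0 .
\end{equation}
The first term on the right does not depend on $i$, so it has to be included only once in
the nonnegative measure
$$
\sigma=\mu_{3\eps_0}+\sum_{1\leq i\leq r}\Big(2\mu_{v_{i5}}
+\sum_{j,t}|w_jc_t|\,\mu_{tv_{ij}}\Big)+7\eta\,\rho .
$$
Put $u=\sigma(a)\in C_e$. By \eqref{dom}, $\bar a(v_{i1})+\bar a(v_{i2})\preceq u$ for all
$i$. Hence the vectors $x_i=\bar a(v_{i1})-\bar a(v_{i2})$ satisfy
$-u\preceq x_i\preceq u$.

The total mass $W$ of $\sigma$ lies between $2r+1$ and $2r+3$. By (a), the table and Lemma
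\ref{markov}, for \emph{every} $s$,
\begin{equation}\label{cheap}
\sigma(f_s)\leq2+r\cdot6\cdot\sum_t3t|c_t|+7\eta r^9\leq4 .
\end{equation}

\medskip\noindent
\emph{Step 3: choice of signs.}
Take $s$ from Lemma \ref{signs}, and put
$$
\theta=\frac1W\Big(\sigma-\frac4r\sum_is_i(\mu_{v_{i1}}-\mu_{v_{i2}})\Big).
$$
Its total mass is $1$, and $\sum_x|\theta(x)|\leq(W+8)/W\leq3$. Next,
$W\theta(a)=u-\frac4r\sum_is_ix_i\in N_e$. Finally, the table gives
$\mu_{v_{i1}}(f_s)-\mu_{v_{i2}}(f_s)=2s_i$, so by \eqref{cheap}
$$
\theta(f_s)\leq\frac{4-8}{W}\leq-\frac1r .
$$
This proves \eqref{goal}.
\end{proof}

\section{Averages over perfect matchings}

Let $X_j$ be the set of matchings of $K_n$ with $j$ edges. For a real function $g$ on the
perfect matchings and $G\in X_j$, let $g_j(G)$ be the mean of $g$ over the perfect
matchings that contain $G$. The proof of the next lemma is the local-to-global argument
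for random walks on complexes \cite{ko,al}, written out for matchings.

\begin{lemma}\label{decay}
Let $n>4r$ be divisible by $4$. If $g_r=0$, then $\|g_j\|^2\leq\exp(-r/4)\,\|g\|^2$ for
all $j<n/4$.
\end{lemma}

\begin{proof}
Let $D$ send a function on $X_{j+1}$ to the function on $X_j$ obtained by averaging over
the ways of adding an edge. Its adjoint $D^*$ averages over the ways of deleting an edge.
We have $g_j=Dg_{j+1}$, so $\|g_j\|$ is nondecreasing in $j$.

Let $h$ be a function on $X_j$, where $1\leq j\leq n/2-2$. Expanding the square gives
$$
\|D^*h\|^2=\frac1{j+1}\|h\|^2+\frac j{j+1}\,\E\,h(G\cup\{\alpha\})\,h(G\cup\{\alpha'\}).
$$
Here $G$ is uniform in $X_{j-1}$, and $(\alpha,\alpha')$ is a uniform pair of disjoint
edges on the $l=n-2j+2$ vertices missed by $G$. The disjointness (Kneser) graph on the
pairs from an $l$-set has eigenvalues $\binom{l-2}2$, which is simple and belongs to the
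constants, $-(l-3)$ and $1$. With $\gamma_j=\binom{n-2j}2^{-1}$, the expectation above is
therefore at most $\|Dh\|^2+\gamma_j(\|h\|^2-\|Dh\|^2)$. Thus
\begin{equation}\label{garland}
\|h\|^2-\|D^*h\|^2\geq\frac j{j+1}(1-\gamma_j)\big(\|h\|^2-\|Dh\|^2\big).
\end{equation}

Put $\beta_j=\|g_{j-1}\|^2/\|g_j\|^2$, with $0/0=0$. Since
$\|g_j\|^2=\langle g_{j+1},D^*g_j\rangle$, the Cauchy--Schwarz inequality gives
$\beta_{j+1}\leq\|D^*g_j\|^2/\|g_j\|^2$ when $g_j\neq0$. By \eqref{garland},
$$
(j+1)(1-\beta_{j+1})\geq(1-\gamma_j)\,j\,(1-\beta_j),
$$
and this is trivial when $g_j=0$. Now $\beta_{r+1}=0$ and
$\sum_j\gamma_j\leq\sum_{i\geq2}\frac1{2i(i-1)}=\frac12$. Hence $j(1-\beta_j)\geq r/2$,
and so $\beta_j\leq1-r/n$, for $r<j<n/2$. Multiplying these bounds over $n/4\leq j<n/2$ we
get
$$
\|g_{n/4-1}\|^2\leq(1-r/n)^{n/4}\,\|g_{n/2-1}\|^2\leq\exp(-r/4)\,\|g\|^2 .
$$
\end{proof}

\begin{proposition}\label{pm}
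For large $r$ and $n=8rR=4800r^4$, the vertex set of $PM_n$ carries a parity model of
order $r$ in which every $f_{\omega,s}$ has the form $y(\delta(U))-1$ with $|U|$ odd.
\end{proposition}

\begin{proof}
The key $\omega$ is a uniformly random partition of the vertices of $K_n$ into classes
$A,B,K_1,\dots,K_r$ with
$$
|K_i|=2R,\qquad |B|=3R+1,\qquad |A|=n-2rR-3R-1 .
$$
(In this proof $K_1,\dots,K_r$ denote classes.) The sizes of $A$ and $B$ are odd. For
$\nu\in\T$, let $\mu_{\omega,\nu}$ be uniform on the perfect matchings that have
\begin{itemize}
\item $\nu_0$ edges between $A$ and $B$,
\item $\nu_i^+$ edges between $B$ and $K_i$, and $\nu_i^-$ edges between $A$ and $K_i$,
for each $i$,
\item all their other edges inside the classes.
\end{itemize}
Such matchings exist: the classes are large enough, and by \eqref{par} an even number of
vertices is left in each class. Let $V$ be spanned by the functions
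$M\mapsto{\bf 1}[G\subset M]$, $G\in X_r$.

\smallskip
(a) Let $U_s$ be the union of $A$ and the classes $K_i$ with $s_i=+1$. Its size is odd.
Put $f_{\omega,s}(y)=y(\delta(U_s))-1$. On perfect matchings
$0\leq f_{\omega,s}\leq n/2\leq r^9$. A matching in the support of $\mu_{\omega,\nu}$ has
exactly $\nu_0+\sum_i\nu_i^{s_i}$ edges leaving $U_s$.

\smallskip
(b) Fix $\omega$. The \emph{type} of an edge is the unordered pair of the classes of its
ends. All matchings $M$ in the support of $\mu_{\omega,\nu}$ have the same number
$m_\tau(\nu)$ of edges of type $\tau$, and $m_\tau$ is an affine function of $\nu$. Let
$G\in X_r$ have $k_\tau$ edges of type $\tau$, and let $\mathcal O$ be the set of all
matchings in $X_r$ with these numbers. The permutations that preserve each class act
transitively on $\mathcal O$ and preserve $\mu_{\omega,\nu}$. Counting the members of
$\mathcal O$ contained in $M$, we get
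$$
\mu_{\omega,\nu}\{M:G\subset M\}=\frac1{|\mathcal O|}\prod_\tau\binom{m_\tau(\nu)}{k_\tau}.
$$
This is a polynomial in $\nu$ of degree at most $\sum_\tau k_\tau=r$.

\smallskip
(c) Let $g\perp V$, so that $g_r=0$, and fix $\nu$. Draw $\omega$, and then draw $M$ from
$\mu_{\omega,\nu}$. Let $G$ consist of the edges of $M$ that are not inside $A$. Their
number $j$ depends only on $\nu$, and
$$
j\leq\tfrac12(n-|A|+3R)=rR+3R+\tfrac12<n/4 .
$$
Given $\omega$ and $G$, the rest of $M$ is a uniform perfect matching of the vertices
missed by $G$. So $\mu_{\omega,\nu}(g)=\E[\,g_j(G)\mid\omega\,]$. The law of $G$ is
invariant under all permutations of the vertices, so it is uniform on $X_j$. By Jensen's
inequality and Lemma \ref{decay},
$$
\E_\omega\,\mu_{\omega,\nu}(g)^2\leq\|g_j\|^2\leq\exp(-r/4)\,\|g\|^2 .
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $r=\lfloor(n/4800)^{1/4}\rfloor$. Fix a perfect matching of the last $n-4800r^4$
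vertices, and let $X$ be the set of perfect matchings of $K_n$ that extend it. Proposition
\ref{pm} gives a parity model on $X$. If $c$ is small enough, then $cn^{1/4}\leq r/32$.
Theorem \ref{crit} then gives $y\in Q$ and an odd set $U$ with
$y(\delta(U))\leq1-1/r\leq1-n^{-1/4}$. The equations $y(\delta(v))=1$ hold because $y$ is
in the affine hull of $X$.
\end{proof}

\section{More on parity models: the cut polytope}

The polytope $PM_n$ is a projection of a face of $COR_{\binom n2}$, which already gives
Theorem \ref{cut} with the exponent $1/8$. To get $1/4$ we build a model directly. Its key
is the one used in Sherstov's pattern matrices \cite{she}.

\begin{proposition}\label{cor}
For large $r$ and $n=6R(3r+2)$, the vertex set of $COR_n$ carries a parity model of order
$r$.
\end{proposition}

\begin{proof}
Identify the vertices with the vectors $x\in\{0,1\}^n$. The affine functions are then the
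polynomials of degree at most $2$ in $x$. Let $V$ consist of the polynomials of degree at
most $r$.

Split the coordinates into $n/2$ pairs. The key is $\omega=(S,b)$, where $S$ selects one
coordinate from each pair and $b\in\{0,1\}^{n/2}$. All these choices are uniform and
independent. Put $z=x_S\oplus b$; each coordinate of $z$ is an affine function of $x$.
Divide the coordinates of $z$ into $3r+2$ fixed blocks of size $3R$. Denote the block sums
by $\nu_0,\nu_1^{\pm},\dots,\nu_r^{\pm}$ and $h_0,h_1,\dots,h_r$. For $\nu\in\T$, let
$\mu_{\omega,\nu}$ be uniform on those $x$ for which the first $2r+1$ sums form the vector
$\nu$ and
\begin{equation}\label{aux}
2h_0=\nu_0+\sum_i\nu_i^+-1,\qquad 2h_i=\nu_i^++\nu_i^-\quad(1\leq i\leq r).
\end{equation}
By \eqref{par} these $h_i$ are integers in $[0,3R]$, so such $x$ exist.

\smallskip
(a) Regarding the block sums as functions of $x$, put
$$
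f_{\omega,s}=\ell_s(\nu)+\Big(\nu_0+\sum_i\nu_i^+-1-2h_0\Big)^2
+\sum_i(\nu_i^++\nu_i^--2h_i)^2 .
$$
If all the squares vanish, then \eqref{par} holds, so $\nu_0+\sum_i\nu_i^{s_i}$ is odd and
$\ell_s(\nu)\geq0$. Otherwise the squares add up to at least $1$, while
$\ell_s(\nu)\geq-1$. Thus $f_{\omega,s}\geq0$. Also $f_{\omega,s}\leq3n^2\leq r^9$, and
$f_{\omega,s}=\ell_s(\nu)$ on the support of $\mu_{\omega,\nu}$.

\smallskip
(b) Under $\mu_{\omega,\nu}$ the blocks of $z$ and the coordinates outside $S$ are
independent, and the latter are uniform. A product of $k$ distinct coordinates of $z$ from
a block with sum $l$ has mean $\binom lk/\binom{3R}k$. By \eqref{aux} all block sums are
affine in $\nu$. So the mean of each $g\in V$ is a polynomial in $\nu$ of degree at most
$r$.

\smallskip
(c) If $g\perp V$, its Walsh expansion involves only sets $T$ with $|T|>r$. Let $g_S$ be
the average of $g$ over the coordinates outside $S$. It keeps exactly the terms with
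$T\subset S$, and this inclusion has probability at most $2^{-|T|}$. We have
$\mu_{\omega,\nu}(g)=\E_z\,g_S(z\oplus b)$, where the law of $z$ depends only on $\nu$.
Since $b$ is uniform, Jensen's inequality gives
$$
\E_\omega\,\mu_{\omega,\nu}(g)^2\leq\E_S\|g_S\|^2\leq2^{-r}\|g\|^2\leq\exp(-r/4)\,\|g\|^2 .
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
Take the largest $r$ with $n'=6R(3r+2)\leq n$, so that $r=\Theta(n^{1/4})$. A lift of
$COR_n$ gives a lift of its projection $COR_{n'}$ of the same degree. All the functions
$f_{\omega,s}$ of Proposition \ref{cor} are nonnegative on $COR_{n'}$. By Theorem
\ref{crit} the degree exceeds $\exp(r/32)$.
\end{proof}

We end with two questions that the method leaves open.

\begin{description}
\item[Question 1.] Do hyperbolic lifts of $PM_n$ and $COR_n$ need degree $2^{\Omega(n)}$,
as linear lifts do? Both polytopes have linear lifts of size $2^{O(n)}$, and we have no
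reason to think that the exponent $1/4$ is sharp.
\item[Question 2.] For maximum constraint satisfaction problems, semidefinite relaxations
of polynomial size approximate no better than sums of squares of constant degree
\cite{lrs}. Is the same true of hyperbolic relaxations of polynomial degree? Our argument
produces relative errors that are only inverse polynomial in $n$.
\end{description}

\end{document}
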